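\documentclass[12pt,a4paper,leqno]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\DeclareMathOperator{\sch}{sc}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title{A Poincar\'e--Bendixson Theorem for Advance-Delay Equations and the Phase Plane of Lattice Traveling Waves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a Poincar\'e--Bendixson theorem for the advance-delay equation $\dot x(t)=f(x(t-1),x(t),x(t+1))$, where $\partial_1f\,\partial_3f>0$, and for the corresponding cyclic systems. Consequently, traveling waves of nonzero speed in cooperative nearest-neighbor lattices cannot be spatially chaotic. For discrete reaction-diffusion equations we show more: a bounded wave of given nonzero speed is determined by its values at two adjacent sites. As an application, we list all bounded moving waves of the discrete Nagumo equation, monotone or not, at every coupling strength. The main tool is an integer-valued Lyapunov function that counts the flux of sign changes through the moving frame.
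\end{abstract}

\section{Introduction}

The purpose of this article is to recover phase plane analysis for differential equations that depend monotonically on both a delayed and an advanced argument.

\subsection{Motivation}

Our object of study is the mixed-type functional differential equation (abbr.\ MFDE)
\begin{align}\label{mfde}
\dot x(t)=f(x(t-1),x(t),x(t+1)),
\end{align}
with $f\in C^1(\R^3,\R)$ and \textit{two-sided monotone feedback} $\partial_1f\,\partial_3f>0$. The basic example comes from the discrete reaction-diffusion equation
\begin{align}\label{lde}
\frac{\mathrm d}{\mathrm ds}u_j=u_{j-1}-2u_j+u_{j+1}+g(u_j),\qquad j\in\Z,
\end{align}
which describes coupled excitable cells and populations in patchy habitats; see \cite{ChGu03,Ke87}. A \textit{traveling wave} $u_j(s)=x(j+cs)$ with speed $c\neq0$ solves
\begin{align}\label{tw}
c\dot x(t)=x(t-1)-2x(t)+x(t+1)+g(x(t)).
\end{align}

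In a continuous medium, the counterpart of \eqref{tw} is the planar ODE $c\dot x=\ddot x+g(x)$, and all bounded waves can be read off its phase portrait. On the lattice, two obstacles appear. First, the state space of \eqref{mfde} is infinite-dimensional and the initial value problem is ill-posed in both time directions. Second, for $c=0$ the lattice really is more complicated than the continuum: its steady states can form a horseshoe \cite{HeStVo26,Ke87}. We therefore ask whether such complexity can travel, or whether the Poincar\'e--Bendixson theorem of Mallet-Paret and Sell \cite{MPSe96b} for delay equations survives the addition of an advanced argument. To our knowledge this question has remained open.

\subsection{The missing phase plane}

Three methods are commonly used in place of a phase plane. The first is comparison. It gives existence and uniqueness of monotone fronts, both in the bistable case \cite{MP99b,Zi92} and in the monostable case \cite{ChGu03}. However, it says little about profiles that oscillate around an unstable state.

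The second method is perturbation. Fredholm theory \cite{MP99a}, exponential dichotomies \cite{HaSaSc02,MPVL05}, and center manifolds \cite{HuVL07} describe the solutions near a known one, or near the continuum limit \cite{BaChCh03}. The conclusions are local.

The third method is the zero number. If the lattice is coupled in one direction only, then \eqref{mfde} is a delay equation, and the number of sign changes over one delay interval yields a discrete Lyapunov function \cite{MPSe96a}. This is what underlies the theorem in \cite{MPSe96b}. The count works because all sign changes drift through the lattice in the same direction. With two-sided coupling they move both ways, and we replace their number by their signed flux.

\subsection{Main results}

At no extra cost, we treat the cyclic systems
\begin{align}\label{sys}
\dot x^j(t)=f^j\bigl(x^{j-1}(t),x^j(t),x^{j+1}(t)\bigr),\qquad x^{j+N}(t)=x^j(t+1),
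\end{align}
for the unknown $x=(x^0,\dots,x^{N-1})$. We assume that $f^{j+N}=f^j\in C^1(\R^3,\R)$ and that, for a fixed $\sigma\in\{-1,1\}$,
\begin{align}\label{mon}
\sigma\,\partial_1f^j>0\quad\text{and}\quad\sigma\,\partial_3f^j>0\qquad\text{for all }j.
\end{align}
The case $N=1$ is \eqref{mfde}. Larger $N$ covers waves in spatially periodic lattices and the multichromatic waves of \cite{HuMoStSv19}.

A \textit{solution on} $[T,\infty)$ is a continuous $x:[T-1,\infty)\to\R^N$ that satisfies \eqref{sys} for $0\le j<N$ and $t\geq T$. Solutions on $\R$ are called \textit{entire}, and constant ones are \textit{equilibria}. We write $S_hx:=x(\cdot+h)$ and use the topology of locally uniform convergence. For a bounded solution $x$, let $\omega(x)$ be the set of all limits of $S_{t_n}x$ with $t_n\to\infty$. By the Arzel\`a--Ascoli theorem, $\omega(x)$ is a nonempty, compact, connected, $S_h$-invariant set of entire solutions, and the derivatives converge as well. The set $\alpha(x)$ is defined with $t_n\to-\infty$. Finally, the \textit{planar projection} is
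\begin{align}
Px:=\bigl(x^0(0),x^1(0)\bigr),
\end{align}
which reads $Px=(x(0),x(1))$ if $N=1$.

\begin{theorem}[Poincar\'e--Bendixson]\label{T1}
Assume \eqref{mon} and let $x$ be a bounded solution of \eqref{sys} on $[T,\infty)$. Then $P$ is injective on $\omega(x)$, and one of the following holds:
\begin{enumerate}
\item[(i)] $\omega(x)$ is a single nonconstant periodic orbit.
\item[(ii)] For every $y\in\omega(x)$, the sets $\alpha(y)$ and $\omega(y)$ consist of equilibria.
\end{enumerate}
Moreover, distinct periodic orbits of \eqref{sys} have disjoint planar projections.
\end{theorem}

\begin{remark}
The reflection $(j,t)\mapsto(-j,-t)$ reverses $\sigma$, so the same holds for $\alpha$-limit sets. Every bounded recurrent solution is constant or periodic. By Poincar\'e recurrence and the variational principle, the shift has zero topological entropy on each compact invariant set of entire solutions. Thus the spatial chaos at $c=0$ is absent for every $c\neq0$, however small.
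\end{remark}

\begin{remark}
The two signs in \eqref{mon} must agree. The equation $\dot x(t)=r(x(t+1)-x(t-1))$ has the solution $\cos\xi t$ whenever $\xi=2r\sin\xi$. For large $r$, one root lies in $(0,\pi)$ and increases with $r$, while another lies in $(2\pi,5\pi/2)$ and decreases. Their ratio is irrational for some $r$, which gives a two-torus as a limit set.
\end{remark}

For \eqref{tw}, the projection is injective on the set of all bounded solutions. Reversing $t$, we may take $c>0$.

\begin{theorem}[phase plane of traveling waves]\label{T2}
Let $g\in C^1(\R,\R)$ and $c>0$.
\begin{enumerate}
\item[(i)] Two bounded entire solutions $y,z$ of \eqref{tw} with $y(0)=z(0)$ and $y(1)=z(1)$ coincide.
\item[(ii)] Let $g(e)=0$ and $g'(e)<0$. Each nonconstant bounded entire solution with $x(+\infty)=e$ eventually stays strictly on one side of $e$. Up to translation, there is at most one such solution for each side. The same holds at $-\infty$.
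\end{enumerate}
\end{theorem}

In other words, the stable homogeneous states of \eqref{lde} behave like saddles of a planar flow, with at most two incoming and two outgoing separatrices.

\subsection{The discrete Nagumo equation}

Consider the cubic
\begin{align}\label{cubic}
g(x)=\rho\,x(1-x)(x-a),\qquad\rho>0,\quad0<a\le1/2.
\end{align}
Here $1/\rho$ is the coupling strength, and the case $a>1/2$ follows by exchanging $x$ and $1-x$. By \cite[Theorem 2.1 and Section 6]{MP99b}, there is at most one $c>0$ for which \eqref{tw} has a solution with $x(-\infty)=0$ and $x(+\infty)=1$, and this solution satisfies $\dot x>0$. We call this speed $c_0$, and set $c_0:=0$ if there is none.

\begin{theorem}[classification of Nagumo waves]\label{T3}
Let $g$ be given by \eqref{cubic} and let $c>0$. Up to translation, the nonconstant bounded entire solutions of \eqref{tw} are precisely:
\begin{enumerate}
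\item[(i)] one solution with $x(-\infty)=a$ and $x(+\infty)=0$;
\item[(ii)] if $c>c_0$, one solution with $x(-\infty)=a$ and $x(+\infty)=1$;
\item[(iii)] if $c=c_0$, one solution with $x(-\infty)=0$ and $x(+\infty)=1$.
\end{enumerate}
\end{theorem}

\begin{remark}
This is the same list as for $c\dot x=\ddot x+g(x)$, apart from the value of $c_0$. If $c<\min_{\lambda>0}(2\cosh\lambda-2+g'(a))/\lambda$, then Lemma \ref{L42} shows that the waves in (i) and (ii) cross the level $a$ infinitely often. They are therefore not covered by the theory of monotone fronts.
\end{remark}

\subsection{Connection to the literature}

Poincar\'e--Bendixson theorems based on discrete Lyapunov functions were obtained for parabolic equations on the circle by Fiedler and Mallet-Paret \cite{FiMP89}, for cyclic ODEs by Mallet-Paret and Smith \cite{MPSm90}, and for cyclic delay systems in \cite{MPSe96b}. Van den Berg, Muna\`o, and Vandervorst \cite{BeMuVa16} carried the method over to the ill-posed Cauchy--Riemann equations, using an abstract theorem for flows with a $\Z$-valued Lyapunov function. Section \ref{S3} follows the strategy of these works. We give the argument in full because our solutions need not be entire.

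The monotonicity of sign changes in tridiagonal systems is due to Smillie \cite{Sm84}. Slijep\v{c}evi\'c \cite{Sl13} extended it to infinite chains by averaging over translation-invariant measures, and obtained an ergodic Poincar\'e--Bendixson theorem. Such averages do not detect isolated intersections, which our flux does. Traveling waves of unidirectional lattices were studied as delay equations by Hoffman and Kennedy \cite{HoKe08}.

Section \ref{S2} constructs the Lyapunov function. Sections \ref{S3}, \ref{S4}, and \ref{S5} prove Theorems \ref{T1}, \ref{T2}, and \ref{T3}.

\section{Zero number and flux}\label{S2}

We call $w$ \textit{admissible} if it is a bounded solution, on $\R$ or on a right half-line, of a system
\begin{align}\label{lin}
\dot w^j=A^j(t)w^{j-1}+B^j(t)w^j+C^j(t)w^{j+1},\qquad w^{j+N}(t)=w^j(t+1).
\end{align}
The coefficients are required to obey the same shift relation as $w$, to be bounded and uniformly continuous, and to satisfy $\sigma A^j,\sigma C^j\geq\delta$ for some $\delta>0$. Differences and derivatives of bounded solutions of \eqref{sys} are admissible. If $w$ is admissible, so are the elements of $\omega(w)$.

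The \textit{position} of a point $(j,t)\in\Z\times\R$ is $t+j/N$, and the words left and right refer to it. On a half-line, we only consider points so far to the right that \eqref{lin} holds near them.

If $i\le l$ and $w^i(t)w^l(t)\neq0$, let $\sch_{i,l}(t)$ be the number of sign changes in $(w^i(t),\dots,w^l(t))$ after deleting zeros, and put $\sch_{l,i}:=-\sch_{i,l}$. Then $\sch_{i,l}+\sch_{l,m}=\sch_{i,m}$. We say that $(j,t)$ is a \textit{multiple zero} if
\begin{align}
w^j(t)=0\quad\text{and}\quad w^{j-1}(t)w^{j+1}(t)\geq0.
\end{align}
In particular, $PS_tw=0$ implies that $(0,t)$ is a multiple zero. An entire admissible $w$ without multiple zeros is called \textit{simple}. The first lemma is essentially that of \cite{Sm84}.

\begin{lemma}\label{L21}
Let $w$ be admissible, $i<l$, and $w^i(t_0)w^l(t_0)\neq0$. For $t\neq t_0$ close to $t_0$, there is no multiple zero $(j,t)$ with $i<j<l$. For small $s>0$,
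\[
\sch_{i,l}(t_0-\sigma s)\geq\sch_{i,l}(t_0)=\sch_{i,l}(t_0+\sigma s).
\]
The inequality is strict if and only if some $(j,t_0)$ with $i<j<l$ is a multiple zero.
\end{lemma}

\begin{proof}
The shift relation plays no role here, so we may reverse time and take $\sigma=1$. By additivity, we may assume that $l-i\geq2$ and $w^j(t_0)=0$ for all $i<j<l$. Let $d_j:=\min\{j-i,l-j\}$. Repeated integration of \eqref{lin} gives first $w^j(t_0+s)=O(|s|^{d_j})$ and then
\begin{align}\label{taylor}
w^j(t_0+s)=(\gamma_j+o(1))s^{d_j}.
\end{align}
Here $\gamma_j\neq0$ has the sign of $w^i(t_0)$ if $j-i<l-j$, and that of $w^l(t_0)$ if $j-i>l-j$. Suppose there is a middle index $j=(i+l)/2$. If the two end signs agree, then $\gamma_j$ has this sign too. Otherwise, the neighbors of $j$ have opposite signs for small $s\neq0$, so the value of $w^j$ affects neither claim.

Hence there are no multiple zeros for small $s\neq0$, and for $s>0$ the count equals $\sch_{i,l}(t_0)\in\{0,1\}$. For $s<0$ it is at least $2$, unless $l-i=2$ and the end signs differ. In that case it stays $1$, and this is the only case without a multiple zero at $t_0$.
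\end{proof}

On an infinite lattice, a block of zeros might have no end. The shift relation excludes this.

\begin{lemma}\label{L22}
Let $w\not\equiv0$ be entire and admissible. For every $t_0$, we have $w^j(t_0)\neq0$ for infinitely many positive and infinitely many negative $j$.
\end{lemma}

\begin{proof}
The sequence $(w^j(t))_{j\in\Z}$ solves a linear ODE in $\ell^\infty$ with norm-continuous coefficients, so it is nonzero for every $t$. Suppose that $w^j(t_0)=0$ for all large $j$. By the shift relation, the same holds at the times $t_0\pm1$. Nothing else about the shift relation will be used. Thus we may take $\sigma=1$, and negative $j$ are handled symmetrically.

Let $Z_i(t)\le\infty$ be the number of sign changes of $(w^j(t))_{j\geq i}$. We claim that $Z_i$ is nonincreasing on any compact interval on which $w^i\neq0$. Write the $i$-th equation as $\dot w^i=(\dot w^i/w^i)w^i$. We obtain a closed linear ODE for $(w^j)_{j\geq i}$ in $\ell^\infty$. Its matrix is $D+L+U$, with $D$ diagonal, $L\geq0$ subdiagonal, and $U\geq0$ superdiagonal. The solution operator is a norm limit of finite products of factors $I+hD$, $I+hL$, $I+hU$, evaluated at suitable times, with $h>0$ small. The first factor preserves signs. The other two amount to inserting nonnegative combinations between adjacent entries and then deleting entries, which creates no sign changes. The claim follows from lower semicontinuity of the count.

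Finiteness of $Z_i(t)$ does not depend on $i$, and it holds at $t_0$. We partition $[t_0,t_0+1]$ into finitely many closed intervals, on each of which some $w^i$ has no zero. By the claim, finiteness holds throughout. Now let $i$ be the largest index with $w^i(t_0+1)\neq0$. By the claim again, $Z_i(t)$ stays bounded as $t\nearrow t_0+1$. However, the computation leading to \eqref{taylor} gives
\[
w^{i+m}(t_0+1+s)=(\gamma_{i+m}+o(1))s^m\qquad\text{for every }m\geq0,
\]
with all $\gamma_{i+m}$ of the same sign. Hence $Z_i(t)\to\infty$, a contradiction.
\end{proof}

A \textit{cut} for $w$ is a right-continuous step function $\kappa:\R\to\Z$, with finitely many jumps in bounded intervals, such that
\begin{align}
\kappa(t+1)=\kappa(t)-N\quad\text{and}\quad w^{\kappa(t\pm)}(t)\neq0\qquad\text{for all }t.
\end{align}
The points $(\kappa(t),t)$ have bounded position. One can picture an observer who keeps pace with the wave by hopping between sites, and who never stands on a zero. The \textit{flux} is the signed number of sign changes hopped over in one period:
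\begin{align}\label{flux}
V(w,\kappa):=-\sigma\sum_{0<t\le1}\sch_{\kappa(t-),\kappa(t)}(t)\in\Z.
\end{align}

A cut is \textit{regular} if there is no multiple zero $(j,t)$ with $j$ between $\kappa(t-)$ and $\kappa(t)$. These definitions make sense for any continuous $w$ obeying the shift relation. We use two immediate properties throughout. First, a regular cut remains a regular cut, with the same flux, under locally uniformly small perturbations of $w$. Second, a cut $\kappa$ for $S_hw$ gives the cut $\kappa(\cdot-h)$ for $w$, which has the same flux and lies further to the right by $h$.

\begin{lemma}\label{L23}
Let $\kappa\le\kappa'$ be cuts for an admissible $w$. Then $V(w,\kappa)\geq V(w,\kappa')$. The inequality is strict if there is a multiple zero $(j,t)$ with $\kappa(t\pm)<j<\kappa'(t\pm)$. Equality holds if $w$ is simple.
\end{lemma}

\begin{proof}
Choose $0=t_0<\dots<t_m=1$ so that $\kappa=i_r$ and $\kappa'=l_r$ are constant on $[t_{r-1},t_r)$, and let $n_r:=\sch_{i_r,l_r}$ on $[t_{r-1},t_r]$. Put $i_{m+1}:=i_1-N$ and $l_{m+1}:=l_1-N$, so that $n_{m+1}(1)=n_1(0)$. Additivity gives
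\[
n_{r+1}(t_r)-n_r(t_r)=\sch_{l_r,l_{r+1}}(t_r)-\sch_{i_r,i_{r+1}}(t_r).
\]
Summing over $r$, we obtain
\[
V(w,\kappa)-V(w,\kappa')=\sigma\sum_{r=1}^m\bigl(n_r(t_{r-1})-n_r(t_r)\bigr).
\]
All three assertions now follow from Lemma \ref{L21}.
\end{proof}

\begin{lemma}\label{L24}
Let $w\not\equiv0$ be entire and admissible.
\begin{enumerate}
\item[(i)] There are regular cuts arbitrarily far to the left and to the right.
\item[(ii)] $w$ is simple if and only if all regular cuts have the same flux. In this case all cuts have the same flux, denoted by $V(w)$.
\item[(iii)] If $w_n\to w$ and all $w_n$ are simple, then $w$ is simple and $V(w_n)=V(w)$ for large $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemmata \ref{L21} and \ref{L22}, multiple zeros occur at only countably many times. Let $t_0$ be none of them. By Lemma \ref{L22}, we can cover $[t_0,t_0+1]$ by finitely many open intervals, on each of which some $w^j$ has no zero. The indices $j$ can be taken as large, or as negative, as we please. A subordinate partition that avoids the exceptional times defines a regular cut. This proves (i).

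Every multiple zero lies between two regular cuts, and any two cuts lie to the left of a third. So (ii) follows from Lemma \ref{L23}. For (iii), any two regular cuts for $w$ both have flux $V(w_n)$ for large $n$.
\end{proof}

Note that $V(w)$ is invariant under translation of $w$ and under multiplication by nonzero constants. In the next two lemmata, $w\not\to0$ refers to $t\to+\infty$.

\begin{lemma}\label{L25}
Let $w$ be admissible with $w\not\to0$. Then $V_\infty(w):=\min_\kappa V(w,\kappa)$ exists and is attained by regular cuts arbitrarily far to the right. Every nonzero $\hat w\in\omega(w)$ is simple, with $V(\hat w)=V_\infty(w)$.
\end{lemma}

\begin{proof}
Let $S_{t_n}w\to\hat w\not\equiv0$ and let $\kappa$ be a regular cut for $\hat w$. For large $n$, the $\kappa(\cdot-t_n)$ are regular cuts for $w$ with flux $V(\hat w,\kappa)$, and they eventually lie to the right of any given cut. By Lemma \ref{L23}, $V(\hat w,\kappa)$ is the minimal flux of $w$. It is therefore independent of $\kappa$, and Lemma \ref{L24} (ii) applies.
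\end{proof}

\begin{lemma}\label{L26}
Let $w_n$ and $w$ be admissible on a common half-line, with $w_n\to w$ locally uniformly. Assume that $w_n\not\to0$, $w\not\to0$, and $V_\infty(w_n)=V_\infty(w)=k$. Then there is $R$ such that, for all large $n$, the function $w_n$ has no multiple zero to the right of $R$, and all its cuts to the right of $R$ have flux $k$.
\end{lemma}

\begin{proof}
Take a regular cut for $w$ with flux $k$, and take $R$ strictly to its right. For large $n$, it is a cut for $w_n$ which already has the minimal flux. Since $w_n$ has cuts arbitrarily far to the right, Lemma \ref{L23} gives both claims.
\end{proof}

\section{Proof of Theorem \ref{T1}}\label{S3}

We first show that all differences within $\Omega:=\omega(x)$ are simple and have the same flux. Then we show that the projection of $x$ eventually stops intersecting itself, so that Bendixson's argument applies.

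Until the final proof, we assume that $\Omega$ contains a nonconstant solution $z^\ast$. Then $\dot x\not\to0$, and we set $k:=V_\infty(\dot x)$. A pair $y,z\in\Omega$ is \textit{good} if either $y=z$, or $y-z$ is simple with $V(y-z)=k$. The set of good pairs is shift-invariant, and it is closed by Lemma \ref{L24} (iii). We write $H(y)$ for the closure of $\{S_hy:h\in\R\}$.

\begin{lemma}\label{L31}
For each $y\in\Omega$, all pairs in $H(y)$ are good. If $h>0$ and $S_hx-x\not\to0$, then $V_\infty(S_hx-x)=k$.
\end{lemma}

\begin{proof}
We may assume that $y$ is nonconstant. Let $p\in(0,\infty]$ be its minimal period, with $p=\infty$ if it has none. We have $\dot y\in\omega(\dot x)$ and $S_hy-y\in\omega(S_hx-x)$. By Lemma \ref{L25}, $\dot y$ is simple with flux $k$, and $S_hy-y$ is simple for $0<h<p$. By Lemma \ref{L24} (iii), $V(S_hy-y)$ is constant on $(0,p)$. It equals $k$, because $(S_hy-y)/h\to\dot y$ as $h\to0$. So all pairs on the orbit of $y$, and hence in its closure, are good. The second claim follows since every element of $\omega(S_hx-x)$ has the form $S_hy-y$ with $y\in\Omega$.
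\end{proof}

Lemma \ref{L31} covers all pairs if $\Omega=\omega(u)$ for some $u\in\Omega$. We now consider the opposite case:
\begin{align}\label{caseB}
\omega(u)\neq\Omega\qquad\text{for all }u\in\Omega.
\end{align}
Then $\Omega$ is not a minimal set, and $u-x\not\to0$ for all $u\in\Omega$.

\begin{lemma}\label{L32}
Assume \eqref{caseB}. Then $V_\infty(u-x)=k$ for all $u\in\Omega$.
\end{lemma}

\begin{proof}
Suppose that $t_n\to\infty$, $S_{t_n}u\to y$, and $S_{t_n}x\to z\notin H(y)$. For every $h\in\R$, the function $S_hy-z$ is a nonzero element of $\omega(S_hu-x)$ and hence simple. Its flux is constant in $h$ by Lemma \ref{L24} (iii). Passing to the closure, we find that
\begin{align}\label{star}
q-z\text{ is simple and }V(q-z)=V_\infty(u-x)\qquad\text{for all }q\in H(y).
\end{align}

Let $M\subset\Omega$ be a compact minimal set and fix $u\in M$. Every $z\in\Omega\setminus M$ arises as above, with $H(y)=M$. Hence $V(q-z)$ takes a single value $k(M)$ for $q\in M$ and $z\in\Omega\setminus M$. Since $V(-w)=V(w)$, the value $k(M)$ is the same for all minimal sets. To compute it, take $M\subset H(z^\ast)$. If $z^\ast\notin M$, then $k(M)=k$ by Lemma \ref{L31}. If $z^\ast\in M$, then $M$ is not a point. As $\Omega\neq M$ is connected, there are $z_n\in\Omega\setminus M$ converging to some $q'\in M$. For $q\in M\setminus\{q'\}$, Lemmata \ref{L24} (iii) and \ref{L31} give $k(M)=V(q-q')=k$.

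Finally, let $u\in\Omega$ be arbitrary and choose limits $y\neq z$ of $S_{t_n}u$ and $S_{t_n}x$. If $z\in H(y)$, then $V_\infty(u-x)=V(y-z)=k$ by Lemma \ref{L31}. Otherwise we apply \eqref{star} with $q$ in a minimal subset of $H(y)$.
\end{proof}

\begin{lemma}\label{L33}
All pairs in $\Omega$ are good. In particular, $P$ is injective on $\Omega$.
\end{lemma}

\begin{proof}
We may assume \eqref{caseB}. Given $y\neq z$ in $\Omega$, choose $t_n,h_n\to\infty$ with
\[
S_{t_n}x\to z,\qquad S_{t_n+h_n}x\to y,\qquad S_{h_n}x\to u\in\Omega.
\]
Changing $h_n$ by $o(1)$, we arrange that it is not a period of $z^\ast$. Then $w_n:=S_{h_n}x-x\not\to0$. By Lemmata \ref{L31} and \ref{L32}, Lemma \ref{L26} applies to $w_n\to u-x$. Since $S_{t_n}w_n\to y-z$, every regular cut $\kappa$ for $y-z$ satisfies
\[
V(y-z,\kappa)=V(w_n,\kappa(\cdot-t_n))=k\qquad\text{for large }n.
\]
We conclude by Lemma \ref{L24} (ii).
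\end{proof}

\begin{lemma}\label{L34}
Assume \eqref{caseB}. Then $t\mapsto PS_tx$ is injective on some right half-line.
\end{lemma}

\begin{proof}
We first show that $S_hx-x\not\to0$ for all $h>0$. Otherwise, all elements of $\Omega$ have a common period $h$. By \eqref{caseB}, the orbit $\gamma^\ast$ of $z^\ast$ is not all of $\Omega$. By connectedness, it is the limit of infinitely many distinct nonconstant periodic orbits $\gamma_n\subset\Omega$. By Lemma \ref{L33}, the $P\gamma_n$ are disjoint Jordan curves. As loops on $[0,h]$, they converge uniformly to $P\gamma^\ast$. So, for large $n$, they all wind around a fixed interior point of $P\gamma^\ast$ and are nested. Hence there is a periodic orbit $\gamma\subset\Omega$ such that $P\gamma$ separates two points of $P\Omega$.

It follows that $PS_{t_n}x=PS_{t_n}u_n$ for some $t_n\to\infty$ and $u_n\in\gamma$, and we may assume $u_n\to u$. Thus $u_n-x$ has the multiple zero $(0,t_n)$, contradicting Lemmata \ref{L26} and \ref{L32}.

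Now suppose that $PS_{t_n+h_n}x=PS_{t_n}x$ with $t_n\to\infty$ and $h_n>0$. Along a subsequence, $h_n\to h\in[0,\infty]$, and
\[
w_n:=\frac{S_{h_n}x-x}{\min\{h_n,1\}}
\]
converges. The limit is $\dot x$ if $h=0$, a positive multiple of $S_hx-x$ if $0<h<\infty$, and $u-x$ with $u\in\Omega$ if $h=\infty$. All these functions, and all $w_n$, have $V_\infty=k$. The multiple zeros $(0,t_n)$ of $w_n$ again contradict Lemma \ref{L26}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
The difference of two distinct periodic or constant solutions is almost periodic, so it belongs to its own $\omega$-limit set. By Lemma \ref{L25} it is simple. This proves the last assertion. It also proves the theorem when $\Omega$ consists of equilibria.

Let $\Omega$ contain a nonconstant solution. Injectivity is Lemma \ref{L33}. Assume that (i) fails. Then there is a bounded solution $v$ with $\omega(v)=\Omega$ such that the $C^1$ curve $\Gamma(t):=PS_tv$ is injective for large $t$. Indeed, under \eqref{caseB} we take $v=x$. Otherwise we take $v\in\Omega$ with $\omega(v)=\Omega$, which is not periodic.

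Let $y\in\Omega$ be nonconstant. Since $\dot y$ is simple, $\nu:=P\dot y\neq0$. By compactness and the injectivity of $P$, there are a short closed segment $\Sigma$, centered at $Py$ and orthogonal to $\nu$, and a time $T'$ such that
\[
\nu\cdot P\dot z>0\qquad\text{whenever }z\in\Omega\cup\{S_tv:t\geq T'\}\text{ and }Pz\in\Sigma.
\]
Thus $\Gamma$ eventually meets $\Sigma$ transversely and always in the same direction. The arc between two consecutive crossings and the part of $\Sigma$ between them form a Jordan curve, which $\Gamma$ cannot cross afterwards. As in the classical proof, the crossing points are therefore monotone along $\Sigma$ and converge. By transversality, each point of $P\Omega$ in the relative interior of $\Sigma$ is a limit of crossing points, so $Py$ is the only one. Every $z\in\Omega$ close to $y$ projects to a curve that meets this relative interior at a small time. Using injectivity once more, we obtain that
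\begin{align}\label{arc}
\{S_sy:|s|\le1\}\text{ is a neighborhood of }y\text{ in }\Omega.
\end{align}

Suppose that $y\in\alpha(z)\cup\omega(z)$ for some $z\in\Omega$. By \eqref{arc}, $S_{t_n}z=S_{s_n}y$ with $|t_n|\to\infty$ and $|s_n|\le1$. Hence $y$ is periodic. Its orbit is closed, and by \eqref{arc} it is open in $\Omega$. It therefore equals $\Omega$, contrary to our assumption. This proves (ii).
\end{proof}

\section{Proof of Theorem \ref{T2}}\label{S4}

From now on, $N=1$ and $\sigma=1$. We show that the flux of a difference of two waves is nonpositive on the far left and nonnegative on the far right. Being nonincreasing, it can never drop.

\begin{lemma}\label{L41}
Let $x$ be a bounded entire solution of \eqref{tw}, and let $G'=g$. As $t\to+\infty$, and as $t\to-\infty$, we have $\dot x\to0$, and the limit values of $x$ form a point or an interval of zeros of $g$. If $x$ is nonconstant and both limits exist, then $G(x(+\infty))>G(x(-\infty))$.
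\end{lemma}

\begin{proof}
The bounded function
\[
E(t):=x(t)x(t-1)-x(t)^2+G(x(t))+\int_{t-1}^t\dot x(s)x(s+1)\,\mathrm ds
\]
satisfies $\dot E=c\dot x^2$. Since $\dot x$ is uniformly continuous, it tends to zero at both ends. By \eqref{tw}, so does $g(x)$. Moreover $E-G(x)\to0$, and the claims follow.
\end{proof}

The difference $w=y-z$ of two bounded entire solutions satisfies
\begin{align}\label{lin2}
c\dot w(t)=w(t-1)+b(t)w(t)+w(t+1),
\end{align}
with $b=-2+\int_0^1g'(z+sw)\,\mathrm ds$. In the next two lemmata, $b$ is any bounded uniformly continuous function and $w\not\equiv0$ is any bounded entire solution of \eqref{lin2}. For $\beta\in\R$ we write
\[
L_\beta w:=c\dot w-w(\cdot-1)-\beta w-w(\cdot+1),\qquad\chi_\beta(\zeta):=c\zeta-2\cosh\zeta-\beta.
\]
The zeros $\zeta=\lambda+\ii\xi$ of $\chi_\beta$ are given by
\begin{align}\label{roots}
c\lambda-\beta=2\cosh\lambda\cos\xi,\qquad c\xi=2\sinh\lambda\sin\xi.
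\end{align}

\begin{lemma}\label{L42}
Let $b(t)\to\beta$ as $t\to+\infty$ (resp., $-\infty$). Then there are $t_n\to+\infty$ (resp., $-\infty$) and a zero $\lambda+\ii\xi$ of $\chi_\beta$, with $\xi\geq0$ and $\lambda\le0$ (resp., $\lambda\geq0$), such that $S_{t_n}w/|w(t_n)|\to\hat w\not\equiv0$, where
\begin{align}\label{modes}
\hat w(t)=Q(t)\ee^{\lambda t}\ \text{ if }\xi=0,\qquad
\hat w(t)=r\ee^{\lambda t}\cos(\xi t+\varphi)\ \text{ if }\xi>0,
\end{align}
and $Q$ is a polynomial. If $\lambda\neq0$, then $w\to0$ at this end.
\end{lemma}

\begin{proof}
We treat $+\infty$; the other end is analogous. Let $\lambda:=\limsup_{t\to\infty}t^{-1}\log|w(t)|\le0$. We first exclude $\lambda=-\infty$ by a weighted estimate in the spirit of \cite{AgNi67}. Define $\mu_n$ by $2\sinh\mu_n=n\pi c$. We claim that
\begin{align}\label{gap}
|\chi_\beta(\pm\mu_n+\ii\xi)|\geq c\qquad\text{for all }\xi\in\R\text{ and all large }n.
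\end{align}
Indeed, if the real part has modulus at most $c$, then $\cos\xi=O(n^{-1}\log n)$. Hence $\xi\in\pi/2+\pi\Z+o(1)$ and $n\pi\sin\xi\in\pi\Z+o(1)$. So the imaginary part $c(\xi\mp n\pi\sin\xi)$ has modulus at least $c(\pi/2-o(1))$.

If $\lambda=-\infty$, then $\ee^{\mu_nt}w\in H^1(\R)$. Choose $T$ with $|b-\beta|\le c/2$ on $[T,\infty)$. Since $L_\beta w=(b-\beta)w$, Plancherel's theorem and \eqref{gap} give
\[
c\|\ee^{\mu_nt}w\|_{L^2}\le\|\ee^{\mu_nt}(b-\beta)w\|_{L^2}\le\frac c2\|\ee^{\mu_nt}w\|_{L^2}+K\ee^{\mu_nT},
\]
with $K$ independent of $n$. Letting $n\to\infty$ forces $w=0$ on $(T,\infty)$, which contradicts Lemma \ref{L22}. Thus $\lambda$ is finite.

Every vertical strip contains finitely many zeros of $\chi_\beta$. Pick $\eta>0$ such that all zeros with $|\operatorname{Re}\zeta-\lambda|\le2\eta$ have real part $\lambda$. Put $m(t):=|w(t)|\ee^{-\lambda t}$, and let $t(s)$ maximize $m(t)\ee^{-\eta|t-s|}$ over $t\geq0$. The points $t(s)$, $s\geq0$, are unbounded. Otherwise $m(s)=O(\ee^{-\eta s})$, contrary to the definition of $\lambda$. Along $t_n=t(s_n)\to\infty$, the triangle inequality gives
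\[
|w(t_n+t)|\le|w(t_n)|\,\ee^{\lambda t+\eta|t|}\qquad\text{for }t\geq-t_n.
\]
Hence a subsequence of $S_{t_n}w/|w(t_n)|$ converges to a smooth $\hat w$ with $L_\beta\hat w=0$, $|\hat w(0)|=1$, and $|\hat w(t)|\le\ee^{\lambda t+\eta|t|}$.

Let $\theta$ be smooth, equal to $0$ near $-\infty$ and to $1$ near $+\infty$. Then $L_\beta(\theta\hat w)=-L_\beta((1-\theta)\hat w)$ is smooth with compact support. Let $F$ be its Laplace transform. We invert on $\operatorname{Re}\zeta=\lambda+2\eta$ to recover $\theta\hat w$, and on $\operatorname{Re}\zeta=\lambda-2\eta$ to recover $(1-\theta)\hat w$. This shows that $\hat w$ is the sum of the residues of $\ee^{\zeta t}F(\zeta)/\chi_\beta(\zeta)$ on the line $\operatorname{Re}\zeta=\lambda$.

On this line, the first equation in \eqref{roots} determines $|\sin\xi|$, and then the second determines $|\xi|$. Nonreal zeros have $\sin\xi\neq0$, and they are simple because $\operatorname{Im}\chi_\beta'=-2\cosh\lambda\sin\xi$. This yields \eqref{modes}.
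\end{proof}

We also need a \textit{maximum principle}: if $b<-2$ on $[s,\infty)$, $w(+\infty)=0$, and $w>0$ on $[s-1,s]$, then $w>0$ on $[s,\infty)$. Otherwise, $w$ attains a nonpositive minimum over $[s-1,\infty)$. At the first minimum point $t>s$ we would have
\[
0=c\dot w(t)=\bigl(w(t-1)-w(t)\bigr)+\bigl(w(t+1)-w(t)\bigr)+(b(t)+2)w(t)>0.
\]
The same argument works on left half-lines.

\begin{lemma}\label{L43}
Let $b(t)\to\beta$ as $t\to+\infty$ (resp., $-\infty$).
\begin{enumerate}
\item[(i)] There are cuts for $w$ arbitrarily far to the right with flux $\geq0$ (resp., to the left with flux $\le0$).
\item[(ii)] If $\beta<-2$ and $w$ is simple with $V(w)=0$, then $w$ tends to zero and eventually has a strict sign at this end.
\end{enumerate}
\end{lemma}

\begin{proof}
We compute the flux of the limit $\hat w$ in \eqref{modes}. If $\xi=0$, then $\hat w$ has no zero on some interval $[s,s+1]$, and $\kappa(t)=-\lfloor t-s\rfloor$ is a regular cut with flux $0$.

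If $\xi>0$, then $\sinh\lambda\sin\xi>0$ by \eqref{roots}. So $\xi=2\pi m+\vartheta$ with an integer $m\geq0$, $0<|\vartheta|<\pi$, and $\sgn\vartheta=\sgn\lambda$. The sign of $\hat w^j(t)$ is that of $\cos\Theta_j(t)$, where $\Theta_j(t):=\xi t+\vartheta j+\varphi$. There are no multiple zeros, so cuts exist and are all regular. When $\hat w^j(t)\neq0$, let $n_j(t)$ be the integer nearest to $\Theta_j(t)/\pi$. Since $|\vartheta|<\pi$, we have $\sch_{i,l}=(n_l-n_i)\sgn\vartheta$. Along a cut, $n_{\kappa(t)}(t)$ is constant between jumps and increases by $(\xi-\vartheta)/\pi=2m$ over one period. Therefore
\begin{align}\label{level}
V(\hat w,\kappa)=-2m\sgn\lambda.
\end{align}
The cuts $\kappa(\cdot-t_n)$ for $w$ have the same flux for large $n$. This proves (i).

In the setting of (ii), suppose that $\xi>0$. Then $m=0$ by \eqref{level}, so $0<\xi<\pi$. Using \eqref{roots} and $\cos\xi\le\xi^{-1}\sin\xi$, we obtain
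\[
-\beta\le2\,\frac{\sin\xi}{\xi}\,(\cosh\lambda-\lambda\sinh\lambda)<2,
\]
a contradiction. Hence $\xi=0$, and $\lambda\neq0$ because $\chi_\beta(0)\neq0$. So $w$ tends to zero, and it has a strict sign on closed unit intervals arbitrarily far out. The maximum principle completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Let $w=y-z\not\equiv0$, and consider $t\to+\infty$. If $w\not\to0$, then $\omega(w)$ contains a nonzero constant by Lemma \ref{L41}. This gives cuts with flux $0$ arbitrarily far to the right. If $w\to0$, then $b$ converges, because $g'$ is constant on the set of limit values of $z$. Thus Lemma \ref{L43} (i) applies. The end $-\infty$ is treated in the same way. By Lemma \ref{L23}, every cut satisfies $0\geq V(w,\kappa)\geq0$. Hence
\begin{align}\label{allsimple}
y-z\text{ is simple and }V(y-z)=0,
\end{align}
which proves (i).

For (ii), we treat $+\infty$; the other end is analogous. By \eqref{allsimple} and Lemma \ref{L43} (ii), the difference of any two distinct bounded entire solutions converging to $e$ eventually has a strict sign. Taking one of them to be $e$ gives the first claim.

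Suppose that $y$ and $z$ converge to $e$ from the same side, say from above, and are not translates of each other. Then $\R$ is the disjoint union of the sets
\[
I_\pm:=\{h\in\R:\pm(S_hy-z)>0\text{ near }+\infty\}.
\]
Both are open by the maximum principle. Choose $\delta>0$ with $g'<0$ on $[e-\delta,e+\delta]$, and $s$ with $e<z<e+\delta$ on $[s-1,\infty)$. For large $h$, we have $|S_hy-e|<\delta$ on $[s-1,\infty)$ and $S_hy<z$ on $[s-1,s]$. So $h\in I_-$. Exchanging $y$ and $z$ shows that $I_+\neq\emptyset$ as well. This contradicts the connectedness of $\R$.
\end{proof}

\section{Proof of Theorem \ref{T3}}\label{S5}

Let $g$ be the cubic \eqref{cubic}. In this section, a \textit{wave} is a nonconstant bounded entire solution of \eqref{tw}. Uniqueness comes from Theorem \ref{T2}, existence from continuation in $c$, and nonexistence from the sliding method \cite{BeNi91}.

\begin{lemma}\label{L51}
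Every wave satisfies $0<x<1$, and $(x(-\infty),x(+\infty))$ is one of $(a,0)$, $(a,1)$, $(0,1)$. For each $c>0$ and $e\in\{0,1\}$, there is at most one wave with $x(+\infty)=e$, up to translation.
\end{lemma}

\begin{proof}
The list of limits follows from Lemma \ref{L41} and $G(a)<G(0)\le G(1)$. At a global maximum above $1$ we would have $0=c\dot x\le g(x)<0$, and a global minimum below $0$ is excluded similarly. So $0\le x\le1$. A zero of $x$ or of $1-x$ would be multiple, contrary to \eqref{allsimple}. Uniqueness is now Theorem \ref{T2} (ii).
\end{proof}

\begin{lemma}\label{L52}
For $e\in\{0,1\}$, let $J_e$ be the set of $c>0$ that admit a wave from $a$ to $e$. Then $J_e$ is open and contains all large $c$.
\end{lemma}

\begin{proof}
The linearization at such a wave is
\[
\Lambda w:=c\dot w-w(\cdot-1)-bw-w(\cdot+1),\qquad b:=g'(x)-2.
\]
The limits $\beta_\pm:=b(\pm\infty)$ satisfy $\beta_->-2>\beta_+$. We use the following result of Mallet-Paret \cite[Theorems A and C]{MP99a}. If $\chi_{\beta_\pm}$ have no zeros on the imaginary axis, then $\Lambda:W^{1,\infty}(\R)\to L^\infty(\R)$ is Fredholm. Its index is the net number of zeros of $\chi_\beta$ that cross the axis from right to left as $\beta$ moves from $\beta_-$ to $\beta_+$. By \eqref{roots}, the only crossing occurs at $\zeta=0$ and $\beta=-2$, where $\mathrm d\zeta/\mathrm d\beta=1/c$. So the index is $1$.

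By Lemmata \ref{L23} and \ref{L43} (i), every nonzero $w\in\ker\Lambda$ is simple with flux $0$. By Lemma \ref{L43} (ii), it has a strict sign near $+\infty$. This sign is locally constant on $\ker\Lambda\setminus\{0\}$ by the maximum principle, and it is odd in $w$. Hence $\dim\ker\Lambda\le1$ and $\Lambda$ is surjective. The implicit function theorem gives uniformly close solutions for nearby $c$. By Lemma \ref{L51}, they have the same limits.

For large $c$, the function $X(\tau):=x(c\tau)$ has to solve
\[
X'-g(X)=X(\cdot-1/c)-2X+X(\cdot+1/c).
\]
The right-hand side is a linear map $W^{1,\infty}\to L^\infty$ of norm at most $2/c$. Let $X_0$ be a solution of $X'=g(X)$ from $a$ to $e$. Since $g'(a)>0>g'(e)$, variation of constants gives a bounded right inverse of $w\mapsto w'-g'(X_0)w$. The contraction principle yields a solution close to $X_0$ for all large $c$.
\end{proof}

\begin{lemma}\label{L53}
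If $0<c<c_0$, then $c\notin J_1$.
\end{lemma}

\begin{proof}
Let $x$ be a wave from $a$ to $1$ with speed $c$, so that $\inf x>0$. Let $\phi$ be the wave from $0$ to $1$ with speed $c_0$. Since $\dot\phi>0$, the function $w_h:=x-S_h\phi$ satisfies
\begin{align}\label{super}
c\dot w_h>w_h(\cdot-1)-2w_h+w_h(\cdot+1)+g(x)-g(S_h\phi).
\end{align}
Its limits are $a$ and $0$, so a negative infimum is attained at some point $t$. There we have $x(t)<\phi(t+h)<1$, and $g(x(t))<g(\phi(t+h))$ by \eqref{super}. As $g$ decreases near $1$, the value $x(t)$ is bounded away from $1$. Also $\phi(t+h)>\inf x$. Hence $T_1-h\le t\le T_2$, with $T_1,T_2$ independent of $h$.

In particular, $w_h\geq0$ for $h<T_1-T_2$. The number $h^\ast:=\sup\{h:w_h\geq0\}$ is finite because $x<1$. As $h\searrow h^\ast$, the points of negative minimum stay bounded. So $w_{h^\ast}\geq0$ has a zero, and this contradicts \eqref{super}.
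\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Let $c_n\in J_e$ converge to $c>0$, and fix $0<\delta<a$. Translate the corresponding waves so that $|x_n(0)-e|=\delta$ and $|x_n-e|\le\delta$ on $[0,\infty)$. A subsequence converges to a wave $x$ with speed $c$ and $x(+\infty)=e$. By Lemma \ref{L51}, $x(-\infty)=a$ unless $e=1$ and $c=c_0$. Hence $J_0$ is closed in $(0,\infty)$, and $J_1\cap(c_0,\infty)$ is closed in $(c_0,\infty)$. By Lemma \ref{L52}, we obtain $J_0=(0,\infty)$ and $J_1\supset(c_0,\infty)$.

If $c=c_0>0$, then the wave from $0$ to $1$ is the only one ending at $1$, by Lemma \ref{L51}. If $c<c_0$, then no wave ends at $1$, by Lemma \ref{L53} and the definition of $c_0$. Lemma \ref{L51} gives uniqueness and shows that the list is complete.
\end{proof}

\end{document}
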